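# Optimal proof systems exist outside NP

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove unconditionally that some set outside NP has an optimal proof system. This answers a question of Köbler and Messner (1998) and Messner (2000). The set can be taken in NTIME$(n^{\gamma(n)})$ for any computable, nondecreasing, unbounded $\gamma$, and the proof relativizes.

The analogous statement for p-optimal proof systems has no relativizing proof. We construct an oracle relative to which the sets with p-optimal proof systems are exactly the nonempty sets in P, and the polynomial hierarchy is infinite.

## 1. Introduction

A *proof system* for a set $L$ is a polynomial-time computable function $f$ with range $L$ [CR79]. If $f(w)=z$, then $w$ is an $f$-proof of $z$. The system $f$ is *optimal* if, for every proof system $g$ for $L$, each $g$-proof $w$ has a corresponding $f$-proof of $g(w)$ of length polynomial in $|w|$. It is *p-optimal* if this $f$-proof can be computed from $w$ in polynomial time [KP89].

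Every nonempty set in NP has an optimal proof system, and every nonempty set in P has a p-optimal one. Köbler and Messner [KM98] and Messner [Mes00] asked whether there are other examples.

> **Question 1.** Does some set outside NP have an optimal proof system?
>
> **Question 2.** Does some set outside P have a p-optimal proof system?

Question 1 is the question Q1 of Egidy and Glaßer [EG25]. Both questions are listed as open in [Egi26a], and the first again in [Egi26b].

### Previous results

All known positive answers were conditional.

- TAUT has an optimal proof system if NE = coNE [KP89], and even if NEE = coNEE [KMT03].
- Question 1 has a positive answer if NP = coNP, and Question 2 has one if P = NP [Mes00].
- If NP does not have measure 0 in E, then some set in NE∖NP has an optimal proof system [CFM14].

On the negative side, no coNE-hard set has an optimal proof system [Mes99]. Egidy and Glaßer [EG25] gave an oracle relative to which no set in PSPACE∖NP has an optimal proof system. They gave another relative to which no set outside nondeterministic quasi-polynomial time (NQP) has one. Relative to that oracle, no set outside NQP has a p-optimal proof system either.

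### New results

**Theorem 1.** *Let $\gamma:\mathbb N\to\mathbb N_{\ge1}$ be computable, nondecreasing and unbounded. There is a set in $\mathrm{NTIME}(n^{\gamma(n)})\setminus\mathrm{NP}$ that has an optimal proof system. This holds relative to every oracle.*

This settles Question 1. By the oracles of [EG25], no relativizing proof can also place the set in PSPACE, or produce an example outside NQP.

**Theorem 2.** *For every oracle $A$ there is a sparse set $Z$ such that, relative to $A\oplus Z$, every set with a p-optimal proof system is in P. In particular, this property holds relative to an oracle that makes the polynomial hierarchy infinite.*

For p-optimal systems, this lowers the bound NQP of [EG25] to P, which is best possible. Together with Messner's result for P = NP, it shows that relativizing methods cannot decide Question 2. We do not decide unrelativized Question 2, nor whether TAUT has an optimal proof system.

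### Method and credits

Our proof of Theorem 1 has parallels in the work of Egidy, Glaßer and Herold [EGH23] on the Boolean hierarchy. Their p-optimal system runs an arbitrary candidate proof system and releases its output only after an auxiliary check. Their oracle construction refutes each candidate if possible, and otherwise trusts it from then on.

We build similar mechanisms into the definition of the language itself. The auxiliary checks, which we call *guards*, then need not be sound for a language given in advance. Every choice of guards yields an optimal proof system (Section 2). A case distinction on the nonuniform complexity of TAUT shows that some choice yields a language outside NP (Section 3).

The proof also uses looking back in the style of Ladner [Lad75]. The first case uses diagonal statements like those of [Mes99]. The second uses chains of local checks, as in Fortnow and Santhanam's proof of the nondeterministic time hierarchy [FS11].

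Theorem 2 (Section 4) uses the witness proof systems and dependency closures of [EGH23]. From [EG25] it takes the idea of running a machine as if a code word were in the oracle.

### Conventions

Strings are binary and $[k]=\{1,\dots,k\}$. A tuple $(x_1,\dots,x_k)$ is encoded by a string of length $2\sum_i(|x_i|+1)$. Finite sets of indices are encoded as bit vectors. We write $\#X$ for the cardinality of $X$, and $X^{\le m}$ for its strings of length at most $m$.

## 2. Guarded languages

Let $N_1,N_2,\dots$ be a standard enumeration of nondeterministic Turing machines, without clocks. For a finite set $I$, write

$$\mathrm{Acc}(I,z,t)\iff\text{some }N_i\text{ with }i\in I\text{ accepts }z\text{ within }t\text{ steps}.$$

With $t$ in unary, this is an NP predicate. It is monotone in $t$.

Fix a nondecreasing unbounded function $\kappa:\mathbb N\to\mathbb N$, computable from $1^n$ in polynomial time, with $\kappa(n)=0$ for $n<16$ and

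$$\kappa(n)\le\min\{\log\log\log n,\ \sqrt{\gamma(n)}\}\qquad(n\ge16).$$

To obtain one, spend $n$ steps computing $\gamma(0),\gamma(1),\dots$. Use the last value found (or 1, if there is none) in place of $\gamma(n)$ in the minimum, and round down.

An *instance* is a string $z=1^k01^n0x$ with $1\le k\le\kappa(n)$ and $|x|\le n$. We write $z=(k,n,x)$. Note that $n<|z|\le n^2$.

A *guard* is a predicate $G_a(I,z)$, defined for instances $z=(k,n,x)$, levels $a\in[k]$ and sets $I\subseteq[k]$, such that

$$\{(I,z,1^{n^a}):G_a(I,z)\}\in\mathrm{NP}.$$

**Definition.** Given a guard $G$, define a set of instances $L=L_G$ by recursion on length.

An index $i$ is *refuted by $n$* if $N_i$ accepts, within $\kappa(n)$ steps, some string $y\notin L$ with $|y|\le\kappa(n)$. Let $I(k,n)$ be the set of $i\in[k]$ that are not refuted by $n$.

Let $z=(k,n,x)$ be an instance and $I=I(k,n)$. A level $a\in[k]$ is an *exit* of $z$ if

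- **(E1)** $G_1(I,z),\dots,G_a(I,z)$ all hold, and
- **(E2)** $a=k$ or $\mathrm{Acc}(I,z,n^a)$.

Put $z\in L$ if and only if $z$ has an exit.

The recursion is well founded because $\kappa(n)<|z|$. Let

$$I_k=\{i\in[k]:L(N_i)\subseteq L\}.$$

Thus, for all $z$ and $t$,

$$\mathrm{Acc}(I_k,z,t)\ \Longrightarrow\ z\in L.\tag{1}$$

**Lemma 3.** *For every guard $G$, the language $L=L_G$ has the following properties.*

(a) *$I_k\subseteq I(k,n)$ for all $k,n$. For each $k$, equality holds for all large $n$.*

(b) *$L\in\mathrm{NTIME}(n^{\gamma(n)})$.*

(c) *If $L\neq\emptyset$, then $L$ has an optimal proof system.*

*Proof.* (a) An index in $I_k$ is never refuted. For any other $i\le k$, the machine $N_i$ accepts some string outside $L$. Hence $i$ is refuted by all large $n$.

(b) We can tabulate $L$ on all strings of length at most $q$, in order of length. This takes $2^{O(q)}$ evaluations of Acc and $G$ on inputs of length $q^{O(q)}$. By exhaustive search, the total deterministic time is $2^{q^{O(q)}}$.

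Take $q=\kappa(n)$. Since $q^{O(q)}=o(2^{2^q})$ and $2^{2^q}\le\log n$, this time is polynomial in $n$. Within the same bound we can compute $I(k,n)$ for $k\le\kappa(n)$. Consequently

$$\mathrm{Exit}=\{(z,1^{n^a}):a\text{ is an exit of the instance }z=(k,n,x)\}$$

is in NP. Guessing and verifying an exit takes time $n^{O(\kappa(n))}$. For all long enough $z$, this is at most $|z|^{\gamma(|z|)}$.

(c) Let $f(z,1^{n^a},v)=z$ if $v$ is an NP certificate for $(z,1^{n^a})\in\mathrm{Exit}$. On other inputs, let $f$ output a fixed member of $L$. Then $f$ is a proof system for $L$. An instance with exit $a$ has an $f$-proof whose length is bounded by a fixed polynomial in $n^a$.

Let $g$ be any proof system for $L$. Let $N_i$ be the machine that on input $z$ guesses $w$ and accepts if $g(w)=z$. Then $L(N_i)=L$, and $N_i$ accepts $g(w)$ within $p(|w|)$ steps for some polynomial $p$.

Let $g(w)=z=(k,n,x)$, and let $a$ be the least exit of $z$.

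- If $k<i$ or $a=1$, then $n^a\le n^i$.
- Otherwise $i\in I(k,n)$ by (a). The level $a-1$ satisfies (E1) but is not an exit. So $N_i$ does not accept $z$ within $n^{a-1}$ steps, and $n^a<n\,p(|w|)$.

Since $n<|g(w)|$ and $i$ is fixed, in both cases $n^a$ is polynomial in $|w|$. ∎

Call an instance $z=(k,n,x)$ *$k$-hard* if $z\in L$ and $\mathrm{Acc}(I_k,z,n^k)$ fails.

**Lemma 4.** *If there is a $k$-hard instance for every $k$, then $L\notin\mathrm{NP}$.*

*Proof.* Suppose $N_i$ accepts $L$ in time $|z|^d$ on inputs of length at least 2. Take $k\ge\max\{i,2d\}$. Then $i\in I_k$, and $N_i$ accepts every $(k,n,x)\in L$ within $n^{2d}\le n^k$ steps. So no instance is $k$-hard. ∎

## 3. Proof of Theorem 1

By Lemmas 3 and 4, it suffices to find a guard that gives $k$-hard instances for all $k$.

Let TAUT be the coNP-complete set of Boolean circuits that output 1 on every assignment. We encode circuits as lists of gates with type labels of fixed width, and $|C|$ is the length of the encoding. If $C$ has an input gate, let $C[b]$ be the result of relabelling its first input gate as the constant $b$. Then $|C[b]|=|C|$, and $C\in\mathrm{TAUT}$ if and only if both $C[0]$ and $C[1]$ are in TAUT.

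For a set $D$, call a length $m$ *$(D,s)$-easy* if there is a string $y$ with $|y|\le s$ such that, for all circuits $C$ with $|C|\le m$,

$$C\in\mathrm{TAUT}\iff(y,C,1^m)\in D.$$

We distinguish two cases according to the truth of the following statement.

> **(H)** There is $D\in\mathrm{NP}$ such that, for every $r\ge1$, there are infinitely many $s$ for which all of $s,s^2,\dots,s^r$ are $(D,s)$-easy.

### Case I: (H) holds

Here the advice for all $k$ levels fits inside a single instance. The guards use it to certify that this instance is not accepted quickly.

Fix $D$ as in (H). By coNP-completeness, from $(I,z,1^t)$ we can compute in polynomial time a circuit $\Gamma(I,z,t)$ that is a tautology if and only if $\mathrm{Acc}(I,z,t)$ fails. There is a positive integer $e$ such that $|\Gamma(I,z,n^a)|\le n^{ea}$ for all instances $z=(k,n,x)$, all $I\subseteq[k]$ and all $a\in[k]$.

Let $G_a(I,z)$ hold if and only if $x$ is a tuple $(y_1,\dots,y_k)$ and

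$$\bigl(y_a,\ \Gamma(I,z,n^a),\ 1^{n^{ea}}\bigr)\in D.$$

This is a guard, since $D$ and $e$ are fixed.

Given $k$, apply (H) with $r=2ek$. Choose $s$ as in (H), so large that $n=s^2$ satisfies

$$k\le\kappa(n),\qquad I(k,n)=I_k,\qquad 2k(s+1)\le n.$$

For each $a\in[k]$, the length $n^{ea}=s^{2ea}$ is $(D,s)$-easy. Let $y_a$ witness this. Then $z=(k,n,(y_1,\dots,y_k))$ is an instance, and

$$G_a(I_k,z)\iff\neg\mathrm{Acc}(I_k,z,n^a)\qquad(a\in[k]).\tag{2}$$

Suppose $\mathrm{Acc}(I_k,z,n^k)$ holds. By (1), $z$ has an exit $a$. By (E1) and (2), $\mathrm{Acc}(I_k,z,n^a)$ fails. Then (E2) forces $a=k$, contradicting the supposition.

So $\mathrm{Acc}(I_k,z,n^k)$ fails. By monotonicity and (2), all $k$ guards hold. Hence $k$ is an exit, and $z$ is $k$-hard.

### Case II: (H) fails

Here an instance carries one circuit per level. At each level, the quickly accepted instances define a sound nondeterministic test for TAUT with short advice. Since (H) fails, the test misses a tautology. A minimal missed tautology passes the guard and lets us continue to the next level.

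**The guard.** Call an instance $(k,n,x)$ *regular* if $x$ is a $k$-tuple of circuits. It *extends* a tuple $p$ if $p$ is an initial segment of $x$. For $a\in[k]$ and a tuple $p$ of $a-1$ circuits, define

$$T(I,k,n,p)=\{C:\text{some regular }z=(k,n,x)\text{ extending }(p,C)\text{ satisfies }\mathrm{Acc}(I,z,n^a)\}.$$

Here $(p,C)$ denotes $p$ with $C$ appended.

Let $G_a(I,z)$ hold if and only if $z=(k,n,(C_1,\dots,C_k))$ is regular and one of the following holds:

- $C_a$ has no input gates and evaluates to 1.
- $C_a$ has an input gate, and both $C_a[0]$ and $C_a[1]$ lie in $T(I,k,n,(C_1,\dots,C_{a-1}))$.

To verify the second condition, guess two instances and two accepting computations of at most $n^a$ steps. So $G$ is a guard. For regular $z$, the value $G_a(I,z)$ does not depend on $C_{a+1},\dots,C_k$.

**Clean tuples.** Fix $k,n$ with $k\le\kappa(n)$ and $I(k,n)=I_k$, and write $T(p)=T(I_k,k,n,p)$.

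A tuple of $a\ge1$ circuits is *clean* if no regular $z=(k,n,x)$ extending it satisfies $\mathrm{Acc}(I_k,z,n^a)$. The empty tuple is also clean. By definition, $(p,C)$ is clean exactly when $C\notin T(p)$.

**Lemma 5.** *Let $a\in[k]$ and let $p$ be a clean tuple of $a-1$ circuits.*

(a) *$T(p)\subseteq\mathrm{TAUT}$.*

(b) *Suppose $T(p)$ and TAUT differ on some circuit of length at most $m$. Then there is $C_a$ with $|C_a|\le m$ such that $(p,C_a)$ is clean and $G_a(I_k,z)$ holds for every regular $z=(k,n,x)$ extending $(p,C_a)$.*

*Proof.* (a) Let $C\in T(p)$, witnessed by $z$. We use induction on the number of input gates of $C$.

By (1), $z$ has an exit $b$. Suppose $b<a$. Then $b<k$, so (E2) gives $\mathrm{Acc}(I_k,z,n^b)$ and hence $\mathrm{Acc}(I_k,z,n^{a-1})$. Since $a-1\ge b\ge1$, this contradicts the cleanness of $p$.

So $b\ge a$, and $G_a(I_k,z)$ holds by (E1). If $C$ has no input gates, it evaluates to 1. Otherwise $C[0],C[1]\in T(p)$, and both are tautologies by induction. In either case $C$ is a tautology.

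(b) By (a), some tautology of length at most $m$ lies outside $T(p)$. Let $C_a$ be one with the fewest input gates. Then $(p,C_a)$ is clean.

If $C_a$ has no input gates, it evaluates to 1. Otherwise $C_a[0]$ and $C_a[1]$ are tautologies of the same length with fewer input gates, so both lie in $T(p)$. In either case the guard holds. ∎

It remains to choose lengths at which Lemma 5(b) applies $k$ times in a row.

**Using the failure of (H).** For each constant $d$, let $D_d$ be the set of triples $(y,C,1^m)$ such that

- $y$ encodes $(I,k,n,p)$, where $k,n$ are in binary, $I\subseteq[k]$ is a $k$-bit vector, and $p$ is a tuple of fewer than $k$ circuits;
- $n^k\le m^d$; and
- $C\in T(I,k,n,p)$.

The second condition ensures that $D_d\in\mathrm{NP}$. Since (H) fails, there is a number $r(d)$ such that

$$\text{for all large }s,\text{ one of }s,s^2,\dots,s^{r(d)}\text{ is not }(D_d,s)\text{-easy}.\tag{3}$$

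**Choosing the lengths.** Fix $k$. First define constants from the top level down. Put $e_k=2$, and for $a=k,\dots,1$ put

$$d_a=k\,e_a,\qquad e_{a-1}=2\,r(d_a)\,e_a.$$

Next choose lengths from the bottom level up. Let $m_0$ be large. For $a=1,\dots,k$, apply (3) with $d=d_a$ and $s=m_{a-1}^2$. This gives $m_a$ such that

$$m_{a-1}^2\le m_a\le m_{a-1}^{2r(d_a)}\quad\text{and}\quad m_a\text{ is not }(D_{d_a},m_{a-1}^2)\text{-easy}.\tag{4}$$

Put $n=m_k^2$. Downward induction using (4) gives $n\le m_a^{e_a}$ for $0\le a\le k$. In particular,

$$n^k\le m_a^{d_a}\quad(a\in[k]),\qquad\log n\le e_0\log m_0.\tag{5}$$

The constants do not depend on $m_0$. So for large enough $m_0$ we also have:

1. $k\le\kappa(n)$ and $I(k,n)=I_k$.
2. $2k(m_k+1)\le n$.
3. For every $a\in[k]$ and every $p=(C_1,\dots,C_{a-1})$ with $|C_b|\le m_b$, the encoding of $(I_k,k,n,p)$ has length at most $m_{a-1}^2$.

For item 3, the length is $O(k\,m_{a-1}+\log n)$, and (5) bounds $\log n$.

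**Building a hard instance.** Start with the empty tuple. Suppose we have a clean tuple $p=(C_1,\dots,C_{a-1})$ with $|C_b|\le m_b$. Let $y$ encode $(I_k,k,n,p)$. By (5),

$$(y,C,1^{m_a})\in D_{d_a}\iff C\in T(p).$$

By item 3 and (4), the sets $T(p)$ and TAUT differ on a circuit of length at most $m_a$. Lemma 5(b) therefore supplies the next circuit $C_a$.

After $k$ steps we obtain $z=(k,n,(C_1,\dots,C_k))$, which is an instance by item 2. All its guards hold, so $k$ is an exit and $z\in L$. Its tuple is clean, so $\mathrm{Acc}(I_k,z,n^k)$ fails. Hence $z$ is $k$-hard.

In both cases, Lemmas 3 and 4 give the required set. For the relativized statement, give all machines access to the oracle and allow oracle gates in circuits. TAUT remains coNP-complete, and every step above is unchanged. This proves Theorem 1. ∎

**Remark.** The proof does not determine which case holds. However, if $\mathrm{coNP}\not\subseteq\mathrm{NP/poly}$, the explicit language of Case II is an example.

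Indeed, if that language is in NP, then for some $k$ it has no $k$-hard instance. For each large $m$, apply Lemma 5(b) repeatedly with length bound $m$ and $n=m^2$. The process must stop before it produces $k$ circuits. So some $T(p)$ with $|p|=O(m)$ agrees with TAUT up to length $m$, and TAUT is in NP/poly.

## 4. Proof of Theorem 2

We first arrange that BPP = P whichever sparse set is later added to the oracle. We then add a sparse set that forces every set with a p-optimal proof system into BPP.

### 4.1 Removing randomness

The following is a variant of Adleman's argument [Adl78].

**Lemma 6.** *For every $A$ there is $R\subseteq0^*$ such that $\mathrm{BPP}^{A\oplus R\oplus S}=\mathrm P^{A\oplus R\oplus S}$ for every sparse $S$.*

*Proof.* For $m=1,2,\dots$ we choose a list of $200m$ strings of length $m$. We store the lists consecutively in the bits $R(0^2),R(0^3),\dots$, and put no other strings in $R$.

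Consider circuits with $A$-gates and $R$-gates whose encoding has length at most $m$. They have at most $m$ inputs and query only strings of length at most $m$. So their behaviour is determined before list $m$ is stored.

Use a random list to estimate the acceptance probability of such a circuit, feeding it a prefix of each string. By Hoeffding's inequality, the error exceeds $1/10$ with probability at most $2e^{-4m}$. Since $2^{m+1}\cdot2e^{-4m}<1$, some list works for all these circuits. Choose such a list.

Let $S$ be sparse and let $M$ be a BPP machine with oracle $A\oplus R\oplus S$. On input $z$, its output as a function of the random bits is computed by a circuit with $A$-gates and $R$-gates: hardwire the polynomially many relevant members of $S$. This circuit has length at most $m=\mathrm{poly}(|z|)$. So we can decide $z$ by reading list $m$, running $M$ with each entry as its random bits, and taking the majority. ∎

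Fix $B=A\oplus R$. Let $f_1,f_2,\dots$ enumerate the clocked polynomial-time oracle transducers. We write $f_j^X$ for $f_j$ with oracle $B\oplus X$. From now on, a *query* means a query to $X$.

### 4.2 The construction

A *$(j,z)$-token* is a string $1^j01^{|z|}0zw$, with $w$ arbitrary. It represents the assertion that $z$ is in the range of $f_j$. A token determines $j$ and $z$. Let $U_\ell(j,z)$ be the set of $(j,z)$-tokens of length $\ell$. Then

$$\#U_\ell(j,z)\ge2^{\ell/2}\quad\text{whenever}\quad\ell\ge2(j+2|z|+2).\tag{6}$$

Let $X$ be a set of tokens. A finite set $Q$ of strings is *$X$-closed* if, for every $(j,z)$-token in $X\cap Q$, there is a computation $f_j^X(\pi)=z$ whose queries all lie in $Q$. Finite unions of $X$-closed sets are $X$-closed. If $Q$ is $X$-closed and $X'$ agrees with $X$ on $Q$, then $Q$ is $X'$-closed.

Call $X$ *$(s,b)$-tame* if, for every $m\ge b$,

- $\#X^{\le m}\le m^{1/s}$, and
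- $X^{\le m}$ is contained in an $X$-closed set of at most $2^{m^{1/s}}$ strings.

There are two kinds of tasks.

- $X$ achieves $\mathrm{Refute}(j,t)$ if, for some $z$, it contains a $(j,z)$-token $u$ with $f_j^X(f_t^X(u))\ne z$.
- $X$ achieves $\mathrm{Prove}(j,z)$ if $z$ is in the range of $f_j^X$.

List all tasks, one for each stage $s=1,2,\dots$. Stage $s$ starts with a number $b_s$ and an $(s,b_s)$-tame set $S_s$ of tokens of length at most $b_s$. Initially $S_1=\emptyset$ and $b_1=1$.

An *$s$-candidate* is a finite $(s,b_s)$-tame set $X$ of tokens with $X^{\le b_s}=S_s$. In particular, $S_s$ is an $s$-candidate. If some $s$-candidate achieves the task of stage $s$, let $S_{s+1}$ be one. Otherwise let $S_{s+1}=S_s$.

Since $S_{s+1}$ is finite, finitely many closed sets witness its $(s,b_s)$-tameness for all $m\ge b_s$. Choose $b_{s+1}>b_s$ so large that $S_{s+1}$ is $(s+1,b_{s+1})$-tame and $b_{s+1}$ bounds the lengths of

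- all strings in those closed sets, and hence all members of $S_{s+1}$;
- all queries of a computation witnessing the task, if it was achieved.

Let $S=\bigcup_sS_s$. Then $S^{\le b_s}=S_s$ for every $s$. So the chosen closed sets are $S$-closed, and

$$\text{if some }s\text{-candidate achieves the task of stage }s,\text{ then }S\text{ achieves it}.\tag{7}$$

For $b_s\le m<b_{s+1}$, let $Q_m$ be the closed set chosen for $m$ at stage $s$. Then, for every $s$ and every $m\ge b_s$,

$$\#S^{\le m}\le m^{1/s},\qquad S^{\le m}\subseteq Q_m,\qquad\#Q_m\le2^{m^{1/s}}.\tag{8}$$

Thus $S$ is sparse. Moreover, whenever $S$ contains a $(j,z)$-token, $z$ is in the range of $f_j^S$.

### 4.3 Local changes give candidates

For a fixed integer $c\ge1$, put

$$W_\ell=\bigcup_{1\le m\le(\ell+1)^c}Q_m.$$

This set is $S$-closed and contains $S^{\le(\ell+1)^c}$. Since (8) holds for every $s$, we have $\#W_\ell\le2^{\ell^{o(1)}}$.

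**Lemma 7.** *Fix $c$ and $s$. The following holds for all large $\ell$, with a threshold independent of $j$ and $z$.*

*Let $V$ consist of one or two $(j,z)$-tokens outside $W_\ell$, each of length $\ell$ or $\ell+1$. Suppose some computation $f_j^{S\cup V}(\pi)=z$ takes at most $(\ell+1)^c$ steps. Then*

$$X=(S\cap W_\ell)\cup V$$

*is an $s$-candidate, and $X$ agrees with $S\cup V$ up to length $(\ell+1)^c$.*

*Proof.* The agreement holds because $S^{\le(\ell+1)^c}\subseteq W_\ell$. The set $X$ is finite, and $X^{\le b_s}=S_s$ once $\ell>b_s$. Also, $X$ agrees with $S$ on $W_\ell$. So $W_\ell$ and each $Q_m$ with $m\le(\ell+1)^c$ are $X$-closed.

It remains to check tameness. For $b_s\le m<\ell$, we have $X^{\le m}=S^{\le m}$, and (8) gives both conditions.

Now let $m\ge\ell$, with $\ell$ large. By (8) for $s+1$,

$$\#X^{\le m}\le m^{1/(s+1)}+2\le m^{1/s}.$$

The given computation is unchanged relative to $X$. Let $F$ be its set of queries. Then $W_\ell\cup V\cup F$ contains $X$ and is $X$-closed, because $W_\ell$ is closed and $\pi$ serves for the tokens in $V$. Its size is at most

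$$\#W_\ell+2+(\ell+1)^c\le2^{\ell^{1/s}}\le2^{m^{1/s}}.\qquad∎$$

### 4.4 P-optimality gives a randomized algorithm

Suppose $f_j^S$ is p-optimal, relative to $B\oplus S$, for its range $L$.

Define $g(0\pi)=f_j^S(\pi)$, and $g(1u)=z$ if $u$ is a $(j,z)$-token in $S$. On all other inputs, let $g$ output a fixed member of $L$. Then $g$ is a proof system for $L$. By p-optimality, there is $t$ such that

$$f_j^S(f_t^S(u))=z\quad\text{for every }z\text{ and every }(j,z)\text{-token }u\in S.$$

So $S$ does not achieve $\mathrm{Refute}(j,t)$. Let $s$ be the stage of this task, and write $h^X=f_j^X\circ f_t^X$. By (7),

$$h^X(u)=z\quad\text{for every }s\text{-candidate }X\text{ and every }(j,z)\text{-token }u\in X.\tag{9}$$

Choose $c$ such that $h^X(u)$ takes at most $|u|^c$ steps for all tokens $u$ and all $X$. Call a $(j,z)$-token $u$ *good* if $h^{S\cup\{u\}}(u)=z$. Let $\alpha_\ell(z)$ be the fraction of good tokens in $U_\ell(j,z)$.

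Choose $\ell_0$ such that, for all $\ell\ge\ell_0$, Lemma 7 applies to $c,s$ and

$$\bigl(\#W_\ell+(\ell+1)^c\bigr)\,2^{-\ell/2}<1/18.\tag{10}$$

Put $\ell(z)=\max\{\ell_0,\ 2(j+2|z|+2)\}$.

**Lemma 8.** *For each $z$, either $\alpha_\ell(z)>2/3$ for all $\ell\ge\ell(z)$, or $\alpha_\ell(z)<1/3$ for all $\ell\ge\ell(z)$.*

*Proof.* Let $\ell\ge\ell(z)$ and $\{\ell_1,\ell_2\}=\{\ell,\ell+1\}$, in either order. We show that $\alpha_{\ell_1}(z)\ge1/3$ implies $\alpha_{\ell_2}(z)>2/3$. Applying this repeatedly in both directions proves the lemma.

Suppose the implication fails. Choose $u\in U_{\ell_1}(j,z)$ and $v\in U_{\ell_2}(j,z)$ independently and uniformly. With probability at least $1/9$, the token $u$ is good and $v$ is not. By independence, (6) and (10), each of the following events has probability less than $1/18$:

- $u\in W_\ell$, or the computation $h^{S\cup\{v\}}(v)$ queries $u$.
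- $v\in W_\ell$, or the computation $h^{S\cup\{u\}}(u)$ queries $v$.

So we can fix a good $u$ and a non-good $v$ for which neither event occurs. With $V=\{u,v\}$,

$$h^{S\cup V}(u)=z\quad\text{and}\quad h^{S\cup V}(v)\ne z.$$

The first computation contains a computation of $f_j$ as required by Lemma 7. The resulting $s$-candidate $X$ contains $v$ and satisfies $h^X(v)\ne z$. This contradicts (9). ∎

**Lemma 9.** *The first alternative of Lemma 8 holds if and only if $z\in L$.*

*Proof.* Suppose $f_j^S(\pi)=z$. Take $\ell\ge\ell(z)$ larger than the running time of this computation. Let $u\in U_\ell(j,z)\setminus W_\ell$. The computation does not query $u$, so Lemma 7 applies with $V=\{u\}$. For the resulting candidate $X$, (9) gives

$$h^{S\cup\{u\}}(u)=h^X(u)=z.$$

So every such $u$ is good, and $\alpha_\ell(z)>17/18$. Hence the first alternative holds.

Conversely, suppose the first alternative holds. Let $s'$ be the stage of $\mathrm{Prove}(j,z)$. Take $\ell\ge\ell(z)$ so large that Lemma 7 applies to $c,s'$. By (6) and (10), there is a good token $u\in U_\ell(j,z)\setminus W_\ell$.

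The computation $h^{S\cup\{u\}}(u)=z$ supplies the hypothesis of Lemma 7 for $V=\{u\}$. We obtain an $s'$-candidate $X$ with $h^X(u)=z$, so $X$ achieves $\mathrm{Prove}(j,z)$. By (7), so does $S$. That is, $z\in L$. ∎

To decide $z$, choose a random $u\in U_{\ell(z)}(j,z)$ and accept if $h^{S\cup\{u\}}(u)=z$. This takes polynomial time with oracle $B\oplus S$. By Lemmas 8 and 9, the error probability is less than $1/3$. Lemma 6 now gives $L\in\mathrm P^{B\oplus S}$. This proves the first assertion of Theorem 2, with $Z=R\oplus S$.

For the second assertion, take an oracle $A$ relative to which the polynomial hierarchy is infinite [Yao85]. For every sparse $Z$, the hierarchy collapses relative to $A\oplus Z$ if and only if it collapses relative to $A$. This is the relativized form of [BBS86, LS86], as stated in [Egi26a, Section 3]. Hence the hierarchy is infinite relative to $A\oplus Z$. ∎
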